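\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\lmax}{\lambda_{\max}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[Exact top eigenvectors of nonhomogeneous matrices]{The
delocalization threshold for exact top eigenvectors of nonhomogeneous
random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the \emph{exact} top eigenvector of an $N\times N$ symmetric
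Gaussian matrix supported on an arbitrary deterministic $d$-regular graph
with spectral gap $\gamma$. When $\gamma^3d\gg\log^2N$ and
$d\le N/\log^4N$, we show that this eigenvector has entries
$O(\sqrt{\log N/N})$ and lies within distance $o(1)$ of a uniform random
vector on the sphere. The condition on $\gamma^3d$ is optimal. In
particular, there are expanders of degree just below $\log^2N$ whose top
eigenvector lives on $N^{o(1)}$ coordinates, even though delocalized
\emph{approximate} top eigenvectors exist as soon as $d\gg\log N$. For band
matrices, the method yields delocalization at the conjectured band width
$N^{5/6}$ up to one logarithm.
\end{abstract}

\maketitle

\section{Introduction}

The eigenvectors of a GOE matrix are uniformly distributed on the sphere,
while those of a diagonal matrix are coordinate vectors. A basic problem of
random matrix theory is to decide which of these behaviors prevails when
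the nonzero entries are confined to a given pattern. The problem has been
studied intensively for band matrices, where the pattern is a lattice, and
for random graphs, where the pattern is itself random. Much less is known
for a fixed pattern that has no symmetry.

In this paper we consider the top eigenvector of a Gaussian matrix with an
arbitrary regular sparsity pattern. Some connectivity is evidently needed
for this vector to spread out. We determine how much: we find the optimal
condition on the degree and the spectral gap of the pattern that forces
delocalization. For expanders, the threshold is not at $d\sim\log N$, where
the outlier eigenvalues disappear, but at $d\sim\log^2N$.

\subsection{Sparse Gaussian matrices}

Let $\Gamma$ be a $d$-regular graph on $[N]$, with self-loops allowed and
counted once. Define the symmetric matrix $X_N$ by
$(X_N)_{xy}=1_{x\sim y}\,\xi_{xy}$, where $(\xi_{xy})_{x\ge y}$ are
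independent standard real Gaussians. The normalized matrix $H=d^{-1/2}X_N$
has variance profile $S_{xy}=d^{-1}1_{x\sim y}$, and the \emph{spectral
gap} of $\Gamma$ is $1-\lambda_2(S)$. A \emph{top eigenvector} is a unit
eigenvector whose eigenvalue has the largest magnitude, chosen in any
measurable way. All parameters may depend on $N$, and $A\ll B$ means that
$A/B\to0$ as $N\to\infty$.

Our starting point is a theorem of Shou and van Handel \cite{SvH}. They
proved that \emph{approximate} top eigenvectors undergo a transition at
$d\sim\log N$, whatever the graph. For $d\ll\log N$, every unit vector $v$
with $\|X_Nv\|_2\ge(1-\varepsilon)\|X_N\|$ has a constant fraction of its
mass on $o(N)$ coordinates. For $d\gg\log N$, there is a delocalized unit
vector with $\|X_Nv\|_2=(1-o(1))\|X_N\|$. That vector is a superposition of
many eigenvectors, and its existence says nothing about any one of them.
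Indeed, the exact eigenvectors of a block diagonal matrix are all
localized. For exact eigenvectors near the edge, the general bound of
Benaych-Georges and P\'ech\'e \cite{BP} ensures only that the mass is
spread over about $d/\log N$ coordinates.

Far more is known for specific models. For one-dimensional band matrices,
the bulk transition at $d\sim N^{1/2}$ was recently established in
\cite{YauYin,ER,Dro}; see \cite{DYYY} for higher dimensions. At the edge,
Sodin \cite{Sod} found a transition of the eigenvalue statistics at
$d\sim N^{5/6}$, and Yang and Yin \cite{YangYin} proved delocalization of
the edge eigenvectors of complex block band matrices for
$d\ge N^{5/6+\varepsilon}$. For Erd\H{o}s--R\'enyi graphs, delocalization
of all eigenvectors sets in at degree of order $\log N$ \cite{HKM,ADK}, and
the edge eigenvectors of random regular graphs are described in
\cite{HHY}. In these random graph models every entry has the same variance.
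The closest result for general patterns is due to Liu and Zou \cite{LZ2},
who prove Tracy--Widom statistics for the extreme \emph{eigenvalues} under
a mixing condition on $S$. In the present model, their condition requires
$d\gg N^{2/3}$.

\subsection{Main results}

We use a strong notion of delocalization, which requires a vector to
resemble a uniform random vector $U_N\in\Sb^{N-1}$ at the level of single
coordinates, of neighborhoods, and as a whole. Products and squares of
vectors are always taken entrywise.

\begin{defn}[Complete delocalization]\label{def:deloc}
A sequence of random vectors $u\in\Sb^{N-1}$ is \emph{completely
delocalized} if the following hold.
\begin{enumerate}[a.]
\item $\|u\|_\infty\le C\sqrt{\log N/N}$ with probability $1-o(1)$, where
$C$ is universal.
\item $\max_a|N(Su^2)_a-1|\to0$ in probability.
\item $u$ and $U_N$ can be coupled so that $\|u-U_N\|_2\to0$ in
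probability.
\end{enumerate}
\end{defn}

Property c.\ implies that the largest mass carried by $\nu N$ coordinates,
which is the measure of delocalization used in \cite{SvH}, is
asymptotically the same for $u$ as for $U_N$. It also implies that the
empirical distribution of the entries of $\sqrt Nu$ is asymptotically
standard Gaussian.

\begin{thm}[Delocalization threshold]\label{thm:main}
Let $u$ be a top eigenvector of $X_N$, and let $0<\gamma\le\frac12$. There
is a universal constant $\gamma_0>0$ so that the following hold.
\medskip
\begin{enumerate}[(i)]
\item \emph{Above the threshold:} suppose that
$$
	\gamma^3\min\{d,N/\log^4N\}\gg\log^2N.
$$
Then $u$ is completely delocalized for every $d$-regular graph with
spectral gap at least $\gamma$.
\medskip
\item \emph{Below the threshold:} suppose that $\gamma\le\gamma_0$,
$d\le N^{1/4}$, and
$$
	\log N\,(\log\log N)^2\ll\gamma^3d\ll\log^2N.
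$$
Then there is a $d$-regular graph with $N-O(d)$ vertices and spectral gap
at least $\gamma$ for which $\|u\|_\infty\ge d^{-3/2}N^{-o(1)}\ge N^{-2/5}$
with probability $1-o(1)$. If in addition $\gamma$ is bounded away from
zero, then with probability $1-o(1)$ a deterministic set of $N^{o(1)}$
coordinates carries $1-o(1)$ of the mass of $u$.
\end{enumerate}
\end{thm}

For expanders, that is, for fixed small $\gamma$, there are therefore two
distinct thresholds. Delocalized approximate top eigenvectors appear at
$d\sim\log N$, but the exact top eigenvector is forced to delocalize only
at $d\sim\log^2N$.

Part (i) is a special case of a criterion for general variance profiles.
Let $S$ be any symmetric stochastic matrix, and let $H$ be symmetric with
independent entries $H_{xy}\sim N(0,S_{xy})$ for $x\ge y$. Define
$$
	P:=\frac{1+S}{2},\qquad
	r_j:=\max_{x,y}\bigg|(SP^j)_{xy}-\frac1N\bigg|,\qquad
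	R_k:=\sum_{j\ge k}r_j.
$$

\begin{thm}[General profiles]\label{thm:general}
Let $0<\gamma\le1$ and $R>0$ satisfy
\begin{equation}\label{eq:mix}
	R_k\le Re^{-\gamma k/2}\quad\text{for all }k\ge0.
\end{equation}
If $R\log^2N\ll\gamma^2$ and $N\gamma^3\gg\log^6N$, then the top
eigenvector of $H$ is completely delocalized.
\end{thm}

We show in Appendix~\ref{sec:mix} that a $d$-regular graph with spectral
gap at least $\gamma\le\frac12$ satisfies \eqref{eq:mix} with
$R=12/(\gamma d)$. This gives Theorem~\ref{thm:main}(i). We also show that
band matrices satisfy \eqref{eq:mix} with $R=CN/d^2$ and
$\gamma=cd^2/N^2$, which gives the following.

\begin{cor}[Band matrices]
Let $d$ be odd, and let $\Gamma$ join the points of $\Z/N\Z$ at distance at
most $\frac{d-1}2$. If $d\gg N^{5/6}\log N$, then the top eigenvector of
$X_N$ is completely delocalized.
\end{cor}

The proof also yields a norm bound that is needed for part (ii). For
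arbitrary patterns, the optimal second-order term in $\|X_N\|$ is of order
$d^{-1/6}\log^{2/3}(N/d)$ \cite{BrvH}. Expansion reduces it considerably.

\begin{thm}[Norm]\label{thm:norm}
Let $\Gamma$ have spectral gap at least $\gamma\le\frac12$, and suppose
that $d\le N^{1/2}$ and $\gamma^3d\gg\log N(\log\log N)^2$. Then
$\|X_N\|\le2\sqrt d+C/(\gamma\sqrt d)$ with probability $1-o(1)$, where $C$
is universal.
\end{thm}

\begin{rmk}
The threshold has a simple heuristic explanation. Returns of the random
walk on $\Gamma$ shift the edge of the spectrum of $H$ by an amount that
can be as large as $R\sim1/(\gamma d)$. Shifts of this kind are known for
sparse and band matrices \cite{LS,LZ1}. In a nonhomogeneous graph the shift
varies from place to place, and so acts as a potential. A potential of size
$R$ is felt by the walk after $R^{-1/2}$ steps. It is therefore averaged
out if $R^{-1/2}$ exceeds the mixing time $\gamma^{-1}\log N$, which is the
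condition $\gamma^3d\gg\log^2N$. Otherwise it can trap the top eigenvector.
\end{rmk}

Let us be clear about the scope of these results. The threshold is optimal
for the class of all patterns with given degree and gap; particular
patterns, such as band matrices, delocalize earlier. When $\gamma\to0$,
part (ii) shows that delocalization fails by a power of $N$, but not that
most of the mass is localized. Finally, the method is specific to the
extreme eigenvectors.

\subsection{Outline}

We study the resolvent $G=(E-H)^{-1}$ at \emph{real} energies above the
spectrum, where it is positive definite, and lower $E$ until it almost
reaches the largest eigenvalue. We never need to know precisely where this
eigenvalue lies. The main step is to show that the squared entries of $Gw$
nearly solve a diffusion equation for every fixed vector $w$, with a
failure probability so small that Gaussian vectors $w$ can detect a single
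eigenvector.

Diffusion equations for squared resolvent entries originate in the work of
Erd\H{o}s, Knowles, Yau and Yin \cite{EKYY}, and we bound high moments by
integration by parts in the manner of \cite{Cha,HKR,LS}. The difficulty
here is that we cannot afford to lose any power of $\log N$.

Section~\ref{sec:prelim} collects Gaussian tools, and
section~\ref{sec:res} derives the resolvent equations. In
section~\ref{sec:deloc} we prove Theorem~\ref{thm:norm} and properties a.\
and b.\ in Theorem~\ref{thm:general}. Section~\ref{sec:sphere} shows that
b.\ implies c. Theorem~\ref{thm:main}(ii) is proved in
section~\ref{sec:loc}.

\section{Preliminaries}\label{sec:prelim}

Until section~\ref{sec:loc}, $S$ is a general symmetric stochastic matrix.
We assume that $N$ is large and set $p:=\lceil\log N\rceil$. We write
$A\lesssim B$ for $A\le CB$.

A bound holds \emph{with overwhelming probability} (w.o.p.) \emph{on} an
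event $\Omega$ if the probability that $\Omega$ occurs and the bound fails
is at most $N^{-A}$, where $A$ can be made arbitrarily large by adjusting
the constants. Such bounds are stable under polynomially many
intersections. As a single large $A$ suffices for the whole paper, all
constants are universal. All $o(1)$ terms are deterministic, and uniform in
the energy $E$ and the vector $w$ below. We will use that
\begin{equation}\label{eq:bvh}
	\|H\|\le3\ \text{ w.o.p.}\qquad\text{if }\max_{x,y}S_{xy}\ll1/p,
\end{equation}
which follows from \cite[Theorem 1.1]{BvH} and Gaussian concentration.

For a probability vector $\mu$, let $s_\mu:=\diag(S\mu)^{1/2}$, and write
$s_a:=s_{e_a}$. Note that $s_\mu^2=\sum_a\mu(a)s_a^2$, that
$\sum_as_a^2=1$, and that $\|s_\mu\|_\HS=1$. For a vector $\psi$ and a
matrix $B$, define
$$
	\|\psi\|_*^2:=\max_a\|s_a\psi\|_2^2=\|S\psi^2\|_\infty,\qquad
	\|B\|_\sharp^2:=\|B\|_\HS^2+p\|B\|^2.
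$$
If $0\le B\le B'$ in the positive semidefinite order, then
\begin{equation}\label{eq:mono}
	\max_{a,b}\|s_aBs_b\|\le\max_a\|s_aB's_a\|,
\end{equation}
and the same holds for $\|\cdot\|_\HS$ and $\|\cdot\|_\sharp$. Indeed,
Cauchy--Schwarz gives $\|s_aBs_b\|^2\le\|s_aBs_a\|\|s_bBs_b\|$ for each of
these norms, and each is monotone on positive semidefinite matrices.

The significance of $\|\cdot\|_\sharp$ is that it is exactly what a
Gaussian vector sees at polynomially small probabilities.

\begin{lem}[Gaussian vectors]\label{lem:gauss}
Let $\xi$ be a standard Gaussian vector in $\R^N$.
\begin{enumerate}[a.]
\item For any matrix $B$, we have $\|B\xi\|_2\le\|B\|_\HS+C\sqrt p\|B\|$
w.o.p.
\item If $Q$ is symmetric and $\PP[|\langle\xi,Q\xi\rangle|>y]\le N^{-2}$,
then $p\|Q\|\lesssim y$. If moreover $Q=B^*B$, then
$\|B\|_\sharp^2\lesssim y$.
\end{enumerate}
\end{lem}

\begin{proof}
Part a.\ is Gaussian concentration. For part b., write
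$\langle\xi,Q\xi\rangle=\pm\|Q\|z^2+Z$ with $z\sim N(0,1)$ independent of
$Z$. The events $z^2\ge p$ and $z^2\le1$ have probability at least $1/N$,
so conditionally on either one the bound $|\langle\xi,Q\xi\rangle|\le y$
fails with probability at most $1/N$. Hence there is a value of $Z$ for
which the bound holds both for some $z^2\ge p$ and for some $z^2\le1$. This
gives $(p-1)\|Q\|\le2y$. If $Q=B^*B$, then
$\PP[\|B\xi\|_2^2\ge\frac12\|B\|_\HS^2]\ge\frac1{12}$ by the Paley--Zygmund
inequality, so $\|B\|_\HS^2\le2y$.
\end{proof}

Next we set up integration by parts. Denote by $\partial_V$ the derivative
of a function of $H$ in the direction of a symmetric matrix $V$. Let
$c_{xy}:=1-\frac12\,1_{x=y}$, so that the derivative $\partial_{xy}$ with
respect to the entry $H_{xy}$ has direction
$c_{xy}(e_xe_y^*+e_ye_x^*)$. Given vector-valued functions
$M_x=(M_{xy})_y$ of $H$ and deterministic weights $\theta_x\ge0$, define
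$$
	D_x(M_x):=\sum_y(H_{xy}M_{xy}-S_{xy}\partial_{xy}M_{xy}),\qquad
	V_x(M_x):=e_xk_x^*+k_xe_x^*,
$$
where $k_x:=(c_{xy}S_{xy}M_{xy})_y$, and let
$$
	D:=\sum_x\theta_xD_x(M_x),\qquad V:=\sum_x\theta_xV_x(M_x),\qquad
	n_x:=\|s_xM_x\|_2.
$$
Note that $k_x=s_xk_x'$ with $\|k_x'\|_2\le n_x$. For scalar functions $f$,
the product rule and Gaussian integration by parts read
\begin{equation}\label{eq:ibp}
	D_x(fM_x)=fD_x(M_x)-\partial_{V_x(M_x)}f,\qquad
	\EE[fD]=\EE[\partial_Vf].
\end{equation}

The following lemma shows that any quantity close to $D$ is small on the
set where a cutoff function equals one. No a priori bound on the
probability of that set is required.

\begin{lem}[Concentration with a cutoff]\label{lem:stein}
Let $\chi$ be a Lipschitz function of $H$ with values in $[0,1]$. Assume
that near the support of $\chi$, $M$ is smooth and $F$ and $\Phi>0$ are
locally Lipschitz. Assume also that on this support $D,M,F,\Phi^{\pm1}$,
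the weights $\theta$, and the gradients of $\chi,M,F,\Phi$ are bounded by
$N^C$. Let $\varepsilon\ge1/N$ and $\delta\le1$ be deterministic. If
w.o.p.\ on $\{\chi>0\}$
$$
	|D-F|\lesssim\varepsilon\Phi,\qquad|F|\lesssim\Phi,\qquad
	|\partial_V\chi|\lesssim\delta\Phi,\qquad
	|\partial_VF|+|\partial_V\Phi|\lesssim\delta\Phi^2,
$$
then $|F|\lesssim(\varepsilon+\sqrt{p\delta})\Phi$ w.o.p.\ on
$\{\chi=1\}$.
\end{lem}

\begin{proof}
Let $y=K(\varepsilon+\sqrt{p\delta})$ with $K\ge1$, and let $Y$ be
$\chi F/(y\Phi)$ truncated to $[-1,1]$. Then
$Y^{2p}\le Y^{2p-1}\chi F/(y\Phi)$. The assumptions give
$|\partial_V(\chi/\Phi)|\lesssim\delta$ and
$(\chi/\Phi)|\partial_VY|\lesssim\delta/y$ outside an exceptional event,
whose contribution is controlled by the polynomial bounds. Writing
$F=D+(F-D)$ and applying \eqref{eq:ibp} with $f=Y^{2p-1}\chi/\Phi$, we
obtain
$$
	\EE Y^{2p}\lesssim\frac{\varepsilon+\delta}{y}\,\EE|Y|^{2p-1}
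	+\frac{p\delta}{y^2}\,\EE Y^{2p-2}+N^{-A}
	\lesssim\frac1K(\EE Y^{2p})^{1-1/p}+N^{-A}.
$$
Thus $\PP[|Y|=1]\le\EE Y^{2p}\le(C/K)^p+CN^{-A}$. It remains to choose $K$
large.
\end{proof}

\section{The resolvent above the spectrum}\label{sec:res}

In this section we fix deterministic parameters $E\le N$, $0<m\le1$,
$\Psi$, $h$ with
\begin{equation}\label{eq:param}
	\max_{x,y}S_{xy}\le\Psi^2,\qquad\Psi\le h\ll p^{-1/2},\qquad
	|E-m-m^{-1}|\le h^2,
\end{equation}
and a vector $w\in\R^N$. When $E>\lmax(H)$, we write
$$
	G:=(E-H)^{-1},\quad g_x:=G_{xx},\quad v:=Sg-m,\quad
	\psi:=Gw,\quad T:=S\psi^2.
$$
We will work on the event
$$
	\Omega:=\Big\{E>\lmax(H),\ \|v\|_\infty\le2h,\
	\max_{a,b}\|s_aGs_b\|_\sharp\le2\Psi\Big\}.
$$
On this event, $\zeta_x:=E-(Sg)_x$ satisfies
\begin{equation}\label{eq:zeta}
	m\zeta_x=1+O(h),\qquad\zeta_x^{-1}=m+m^2v_x+O(h^2).
\end{equation}
Moreover, $\|G\|\le\Tr G=\sum_a(Sg)_a\le2N$ on $\Omega$. All cutoffs below
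are supported in $\Omega$, so they vanish near $\{\lmax(H)=E\}$, and the
regularity assumptions of Lemma~\ref{lem:stein} will be immediate.

The event $\Omega$ only controls averages over neighborhoods. Our first
observation is that pointwise bounds follow.

\begin{lem}[Pointwise bounds]\label{lem:point}
W.o.p.\ on $\Omega$, we have for all $x$
$$
	g_x\le2,\qquad\|Ge_x\|_*\lesssim\Psi,\qquad
	|\psi_x|\lesssim|w_x|+\sqrt p\,\|\psi\|_*.
$$
\end{lem}

\begin{proof}
Let $G^{(x)}$ be the resolvent of $H$ with row and column $x$ removed,
extended by zero, and let $z=He_x$. By the Schur complement formula,
$$
	g_x^{-1}=E-H_{xx}-\langle z,G^{(x)}z\rangle,\qquad
	Ge_x=g_x(e_x+G^{(x)}z),
$$
and $G^{(x)}=G-Ge_xe_x^*G/g_x$. In particular $0\le G^{(x)}\le G$, so that
\eqref{eq:mono} applies. As $z=s_x\xi$ for a standard Gaussian vector $\xi$
independent of $G^{(x)}$, we may use Lemma~\ref{lem:gauss}a conditionally
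on $G^{(x)}$. It gives
$$
	\langle z,G^{(x)}z\rangle^{1/2}\le(Sg)_x^{1/2}
	+C(p\|s_xGs_x\|)^{1/2}\le1+o(1).
$$
As $|H_{xx}|\lesssim\sqrt p\,\Psi\ll1$ and $E\ge2-o(1)$, we obtain
$g_x\le2$. Next,
$\|s_aG^{(x)}z\|_2\lesssim\|s_aG^{(x)}s_x\|_\sharp\le2\Psi$ and
$\|e_x\|_*\le\Psi$ give the second bound. Finally,
$y:=\psi_x/g_x=w_x+\langle z,G^{(x)}w\rangle$ and $G^{(x)}w=\psi-yGe_x$, so
$$
	|y|\le|w_x|+C\sqrt p\,(\|\psi\|_*+\Psi|y|).
$$
The last term can be absorbed as $\sqrt p\,\Psi\ll1$.
\end{proof}

We now derive equations for $g$ and for $\psi^2$. They arise from the two
choices
$$
	M_x^g:=Ge_x/\zeta_x,\qquad
	M_x^\psi:=m(\psi_x+mw_x)\psi+mT_xM_x^g.
$$
The last term is included to cancel the fluctuations of the individual
entries $g_x$, which are too large for our purposes. We also define
$$
	\pi_x:=\sum_{y\ne x}S_{xy}G_{xy}^2.
$$
This is the local shift of the edge that was described in the introduction.

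\begin{lem}[Resolvent equations]\label{lem:eq}
W.o.p.\ on $\Omega$, we have for all $x$
\begin{align}
	D_x(M^g_x)&=g_x-(1+\pi_x)/\zeta_x+O(\Psi^3),\label{eq:geq}\\
	D_x(M^\psi_x)&=\psi_x^2-m^2T_x-m^2w_x^2
	+O(h)\,(\psi_x^2+w_x^2+\|\psi\|_*^2).\label{eq:teq}
\end{align}
Moreover, $0\le\pi_x\lesssim\Psi^2$ and
\begin{equation}\label{eq:rows}
	\|s_xM_x^g\|_2\lesssim\Psi,\qquad
	\|s_xM_x^\psi\|_2\lesssim(|\psi_x|+|w_x|+\|\psi\|_*)\|\psi\|_*.
\end{equation}
\end{lem}

\begin{proof}
The last assertions are immediate from Lemma~\ref{lem:point}. Using
$H\psi=E\psi-w$ and $\partial_VG=GVG$, we compute
\begin{equation}\label{eq:basic}
	D_x(\psi)=\zeta_x\psi_x-w_x-\epsilon_x,\qquad
	\partial_{V_x(\psi)}\psi_x=g_xT_x+\epsilon_x\psi_x,
\end{equation}
where $\epsilon_x:=\sum_{y\ne x}S_{xy}G_{xy}\psi_y=O(\Psi\|\psi\|_*)$.

For $w=e_x$, the first identity reads $D_x(Ge_x)=\zeta_xg_x-1-\pi_x$. If
$k_x$ is the vector associated to $M_x=Ge_x$, then
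$$
	|\partial_{V_x(Ge_x)}\zeta_x|=2|\langle s_xGe_x,s_xGk_x\rangle|
	\le2\|Ge_x\|_*^2\|s_xGs_x\|\lesssim\Psi^3.
$$
Thus \eqref{eq:geq} follows from the product rule in \eqref{eq:ibp}.

The product rule, \eqref{eq:zeta} and \eqref{eq:basic} also give
$$
	D_x(m(\psi_x+mw_x)\psi)=\psi_x^2-m^2w_x^2-mg_xT_x
$$
up to the error in \eqref{eq:teq}. If $k_x$ is now associated to $M^g_x$,
then
$$
	|\partial_{V_x(M_x^g)}T_x|
	=2\big|\big\langle s_x\psi,\,\langle k_x,\psi\rangle s_xGe_x
	+\psi_xs_xGk_x\big\rangle\big|
	\lesssim\Psi^2\|\psi\|_*(\|\psi\|_*+|\psi_x|).
$$
By \eqref{eq:geq} and \eqref{eq:zeta}, it follows that
$D_x(mT_xM^g_x)=mg_xT_x-m^2T_x$ up to the same error. Adding the two
identities yields \eqref{eq:teq}.
\end{proof}

All derivatives that are needed in Lemma~\ref{lem:stein} will be controlled
by a single deterministic estimate.

\begin{lem}[Derivative bound]\label{lem:der}
Let $\theta=\sum_jc_jS\mu_j$, where $c_j\ge0$ and $\mu_j$ are probability
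vectors. For a symmetric matrix $B$, let $f_{ax}:=\|s_aBs_x\|$ and
$$
	\delta(B):=\max_a\sum_jc_j\bigg[
	\|n\|_*\bigg(\sum_x\mu_j(x)f_{ax}^2\bigg)^{1/2}+
	\bigg(\sum_x(S\mu_j)(x)\,n_x^2f_{ax}^2\bigg)^{1/2}\bigg].
$$
Then for any vector or matrix $Z$ and any $a$,
$$
	\|s_aBVZ\|\le\delta(B)\max_x\|s_xZ\|
$$
in both the operator and the Hilbert--Schmidt norm. Moreover,
$$
	|\Tr(s_aBVBs_a)|\le2\delta(B)\max_b\|s_aBs_b\|_\HS.
$$
\end{lem}

\begin{proof}
Fix $a$, and consider the contribution of a single term $\nu=S\mu_j$. Let
$Z'$ be the matrix with rows $\sqrt{\nu_x}\,k_x^*Z$, and let $K$ be the
matrix with columns $\sqrt{\nu_x}\,s_aBk_x$. Then
$$
	\sum_x\nu_x\,s_aB(e_xk_x^*+k_xe_x^*)Z=(s_aBs_{\mu_j})Z'+K(s_{\mu_j}Z).
$$
Recall that $k_x=s_xk_x'$ with $\|k'_x\|_2\le n_x$. In either norm, we
therefore have $\|Z'\|\le\|n\|_*\max_x\|s_xZ\|$ and
$\|s_{\mu_j}Z\|\le\max_x\|s_xZ\|$. On the other hand,
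$\|s_aBs_{\mu_j}\|^2\le\sum_x\mu_j(x)f_{ax}^2$ and
$\|K\|^2\le\|K\|_\HS^2\le\sum_x\nu_xn_x^2f_{ax}^2$. Summing over $j$ proves
the first claim. The contribution of $\nu$ to the trace is
$2\Tr(K^*s_aBs_{\mu_j})$, which proves the second.
\end{proof}

\section{Proof of delocalization}\label{sec:deloc}

Let $\alpha>0$ be a small universal constant. The constants implicit in
$\lesssim$ in this section do not depend on $\alpha$. We assume that a time
scale $t$ and an integer $\ell\ge1$ satisfy
\begin{equation}\label{eq:A}
	R_0\le\frac{\alpha^3}{t^2},\qquad
	R_\ell+\frac tN\ll\frac1{p^3t^2},\qquad\ell\sqrt p\ll t.
\end{equation}
This will allow us to lower $E$ to $E_0:=2+t^{-2}$. To go further, we will
assume in addition that there is an integer $\tau\ge1$ with
\begin{equation}\label{eq:B}
	r_\tau\le N^{-2},\qquad\tau\ll t.
\end{equation}
Under the hypotheses of Theorem~\ref{thm:general}, both assumptions hold
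with $\ell=\lceil8\gamma^{-1}\log p\rceil$, $\tau=\lceil4p/\gamma\rceil$,
and any $t$ for which $t\gamma/p\to\infty$ sufficiently slowly.

\subsection{The control function}

Set $\Psi:=\alpha/t$ and $\omega:=4/(pt)$, and choose $\varrho$ so that
$$
	R_\ell+t/N\ll\varrho^2\ll p^{-3}t^{-2}.
$$
We distinguish two ranges of energies. In the \emph{outer regime}
$E_0\le E\le N$, let $m\in(0,1)$ solve $m+m^{-1}=E$, let $h=\Psi$, and let
$$
	\theta^a:=S(1-m^2S)^{-1}e_a=\frac1{1+m^2}\sum_{j\ge0}
	\bigg(\frac{2m^2}{1+m^2}\bigg)^jSP^je_a.
$$
In the \emph{inner regime} $|E-2|\le t^{-2}$, which is considered only when
\eqref{eq:B} holds, let $m=1$, $h=4/t$, and
$$
	\theta^a:=\frac12\sum_{j<\tau}SP^je_a,\qquad\text{so that}\quad
	(1-S)\theta^a=S(1-P^\tau)e_a.
$$
In both regimes \eqref{eq:param} holds, and $\theta^a=\sum_jc_jSP^je_a$
with $0\le c_j\le1$ and $c_0\ge\frac12$. Since $1-m=\sqrt m/t$ at the outer
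energy $E_0$, the total mass $\sigma:=\sum_jc_j$ is at most $t$ in the
outer regime. It is at most $\tau$ in the inner regime. In particular,
\begin{equation}\label{eq:theta}
	\|\theta^a\|_\infty\le R_0+t/N\lesssim\alpha\Psi^2\ll1/p.
\end{equation}

Write $G=G'+\Delta$, where $G'$ is the resolvent at energy $\max\{E,E_0\}$.
Thus $0\le G'\le G$, and $\Delta=0$ in the outer regime. Define
$$
	\Lambda(E):=\max_{a,b}\,\max\bigg\{\frac{|v_a|}h,\
	\frac{\|s_aGs_b\|_\sharp}\Psi,\
	\frac{\|s_aG's_{P^\ell e_b}\|_\HS}\varrho,\
	\frac{\|s_a\Delta s_b\|}\omega\bigg\}
$$
if $E>\lmax(H)$, and $\Lambda(E):=\infty$ otherwise. Our cutoff will be
$\chi:=\min\{1,(2-\Lambda)_+\}$, which is supported in $\Omega$.

The second term in $\Lambda$ gives $\|s_aGs_b\|\lesssim\Psi/\sqrt p$. This
is too large by a factor $\sqrt p$ to be summed over $t$ steps of the walk.
The last two terms ensure that we need to use it only for the first $\ell$
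steps.

\begin{lem}\label{lem:cut}
Let $\theta=\sum_jc_jSP^j\mu$ for a probability vector $\mu$ and $c_j\ge0$.
Suppose that $\Lambda<2$, and that $\|n\|_*\lesssim\Phi$ and
$\|n\|_\infty\lesssim\sqrt p\,\Phi$ for some $\Phi>0$. Then almost surely
$$
	|\partial_V\chi|\lesssim\delta\Phi,\qquad
	\|\partial_Vv\|_\infty\lesssim\delta\Phi\Psi,\qquad
	\|\partial_V\psi\|_*\lesssim\delta\Phi\|\psi\|_*,
$$
where
$$
	\delta:=\frac\Psi{\sqrt p}\sum_{j<\ell}c_j+
	(\omega1_{\rm inner}+\sqrt p\,\varrho)\sum_{j\ge\ell}c_j.
$$
When $\theta=\theta^a$, we have $p\delta\ll1$.
\end{lem}

\begin{proof}
We first show that $\delta(B)\lesssim\delta\Phi$ for $B=G,G'$ in
Lemma~\ref{lem:der}, with $\mu_j=P^j\mu$. For $j<\ell$ we use
$f_{ax}\le2\Psi/\sqrt p$, which holds by \eqref{eq:mono}. For $j\ge\ell$ we
use
$$
	f_{ax}\le2\omega1_{\rm inner}+\|s_aG's_x\|_\HS.
$$
In this case both $\nu=\mu_j$ and $\nu=S\mu_j$ are mixtures of the vectors
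$P^\ell e_b$, so
$\sum_x\nu_x\|s_aG's_x\|_\HS^2=\|s_aG's_\nu\|_\HS^2\le4\varrho^2$. The
bracket in $\delta(B)$ is therefore
$\lesssim\omega1_{\rm inner}\|n\|_*+\varrho\|n\|_\infty$, as required.

The bounds on $\partial_V\psi=GV\psi$ and on
$\partial_Vv_a=\Tr(s_aGVGs_a)$ now follow from Lemma~\ref{lem:der}. The
same lemma with $Z=Gs_b$ and $Z=G's_{P^\ell e_b}$ shows that the second and
third terms in $\Lambda$ have derivative $\lesssim\delta\Phi$. For the
fourth term, use $\partial_V\Delta=GV\Delta+\Delta VG'$ and take
$Z=\Delta s_b$ or, after transposing, $Z=\Delta s_a$. As $\Psi\le h$, we
conclude that $|\partial_V\chi|\lesssim\delta\Phi$. Finally, for
$\theta=\theta^a$,
$$
	p\delta\le\ell\sqrt p/t+(4\tau/t)1_{\rm inner}+p^{3/2}t\varrho\ll1.
	\qedhere
$$
\end{proof}

We can now combine the above results. Let $\bar v:=\frac1N\sum_av_a$ and
$$
	W:=\max_a\langle\theta^a,w^2\rangle+\|w\|_\infty^2/p.
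$$

\begin{prop}[Self-consistent estimates]\label{prop:self}
Fix $E$ and $w$. W.o.p.\ on $\{\Lambda(E)\le1\}$, the following hold for
all $a$. In the outer regime,
\begin{equation}\label{eq:outer}
	|v_a|\lesssim\alpha\Psi,\qquad
	|T_a-m^2\langle\theta^a,w^2\rangle|\lesssim\alpha W.
\end{equation}
In the inner regime, $E\ge2-\frac12t^{-2}$ and
\begin{equation}\label{eq:inner}
	|v_a|\le\frac2t,\qquad
	\bigg|T_a-\frac{\|\psi\|_2^2}N\bigg|\le
	o(1)\frac{\|\psi\|_2^2}N+2W.
\end{equation}
\end{prop}

\begin{proof}
We apply Lemma~\ref{lem:stein} three times.

\smallskip
\emph{Step 1: the equation for $T$.}
By homogeneity we may assume $\|w\|_\infty=1$. Take $M=M^\psi$,
$\theta=\theta^a$, $\Phi=\|\psi\|_*^2+W$, and
$$
	F=\langle\theta^a,(1-m^2S)\psi^2-m^2w^2\rangle
	=T_a-(P^\tau T)_a1_{\rm inner}-m^2\langle\theta^a,w^2\rangle.
$$
Clearly $|F|\lesssim\Phi$. We have $\|w\|_*^2\le2W$ as $c_0\ge\frac12$, and
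$\|w\|_\infty^2\le pW$. Thus \eqref{eq:teq} gives
$|D-F|\lesssim\sigma h\Phi$, while \eqref{eq:rows} and
Lemma~\ref{lem:point} give $\|n\|_*\lesssim\Phi$ and
$\|n\|_\infty\lesssim\sqrt p\,\Phi$. Lemma~\ref{lem:cut} then yields the
required bounds on the derivatives of $\chi,F,\Phi$ with $p\delta\ll1$. We
conclude that $|F|\lesssim(\sigma h+o(1))\Phi$ for all $a$.

In the outer regime $\sigma h\le\alpha$. Maximizing over $a$ shows that
$\|\psi\|_*^2\lesssim W$, and the bound on $T$ follows. In the inner regime
$\sigma h\ll1$, and $(P^\tau T)_a=(1+O(1/N))\|\psi\|_2^2/N$ by
\eqref{eq:B}. Maximizing over $a$ shows that
$\Phi\lesssim\|\psi\|_2^2/N+W$, and the bound on $T$ follows again.

\smallskip
\emph{Step 2: the equation for $v$.}
Take $M=M^g$, $\theta=\theta^a$, $\Phi=1/t$, and
$$
	F=\langle\theta^a,(1-m^2S)(g-m)\rangle=v_a-(P^\tau v)_a1_{\rm inner}.
$$
By \eqref{eq:geq} and \eqref{eq:zeta}, $|D-F|\lesssim\sigma h^2$. As
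$\|n\|_\infty\lesssim\Psi\le\Phi$, Lemma~\ref{lem:cut} applies, and we
obtain $|F|\lesssim\sigma h^2+o(1/t)$. In the outer regime this gives
$|v_a|\lesssim\alpha\Psi$. In the inner regime,
$(P^\tau v)_a=(SP^\tau g)_a-1=\bar v+O(1/N)$, so
\begin{equation}\label{eq:osc}
	\|v-\bar v\|_\infty\ll1/t.
\end{equation}

\emph{Step 3: the equation for $\bar v$ in the inner regime.}
Take $M=M^g$ and $\Phi=t^{-2}$, and let $\theta$ be the uniform probability
vector. Since $\zeta_x^{-1}=1+v_x+v_x^2-(E-2)+O(t^{-3})$ and
$\frac1N\sum_xg_x=1+\bar v$, equation \eqref{eq:geq} gives
$$
	D=F+O(\Psi^2),\qquad F:=E-2-\frac1N\sum_xv_x^2.
$$
Here $\|n\|_\infty\lesssim\alpha t\Phi$. As $\theta=SP^\ell\theta$, we may
apply Lemma~\ref{lem:cut} with the single coefficient $c_\ell=1$. The
assumptions of Lemma~\ref{lem:stein} then hold with $\varepsilon=\alpha^2$
and $\delta=\alpha t(\omega+\sqrt p\,\varrho)\lesssim\alpha/p$. Hence
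$|F|\lesssim\sqrt\alpha\,t^{-2}$, so $|F|\le\frac12t^{-2}$ for small
$\alpha$. This implies $E\ge2-\frac12t^{-2}$ and
$\bar v^2\le\frac32t^{-2}$. Together with \eqref{eq:osc}, we obtain
$|v_a|\le2/t$.
\end{proof}

We will apply Proposition~\ref{prop:self} and Lemma~\ref{lem:point} to
random vectors $w$ that are independent of $H$. By Fubini's theorem and
Markov's inequality, w.o.p.\ on $\{\Lambda(E)\le1\}$ the matrix $H$ is such
that their conclusions fail with conditional probability at most $N^{-3}$.
This is the form needed in Lemma~\ref{lem:gauss}b.

\subsection{Approaching the spectrum}

We now lower $E$ along a deterministic grid of mesh at most $N^{-10}$ that
contains $N$ and $E_0$ and has polynomially many points. If
$\Lambda(E)\le\frac23$, then $\|G\|\le2N$, and so $\Lambda\le1$ at all
energies of the same regime within distance $N^{-10}$ of $E$. It therefore
suffices to show that the bound $\Lambda\le1$ improves itself at the grid
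points.

\begin{prop}[Outer regime]\label{prop:outer}
Assume \eqref{eq:A}. Then w.o.p.\ $\Lambda(E)\le1$ for all $E\in[E_0,N]$,
and $\Lambda(E_0)\le\frac12$. In particular, $\lmax(H)<2+t^{-2}$.
\end{prop}

\begin{proof}
At $E=N$ we have $\|G\|\le2/N$ by \eqref{eq:bvh}, so $\Lambda=o(1)$.
Suppose that $\Lambda(E)\le1$ at a grid point. Take $w=s_\mu\xi$, where
$\xi$ is standard Gaussian and $\mu=P^ie_b$ with $i\in\{0,\ell\}$. By
Lemma~\ref{lem:gauss}a and \eqref{eq:theta}, w.o.p.
$$
	W\lesssim\max_a\langle\theta^a,S\mu\rangle+\|S\mu\|_\infty
	\lesssim R_i+t/N.
$$
As $\|s_aGs_\mu\xi\|_2^2=T_a\lesssim W$ by \eqref{eq:outer},
Lemma~\ref{lem:gauss}b yields
$\|s_aGs_\mu\|_\sharp^2\lesssim R_i+t/N$. This is $\lesssim\alpha\Psi^2$
for $i=0$ and $\ll\varrho^2$ for $i=\ell$. Since also
$\|v\|_\infty\lesssim\alpha\Psi$, we obtain $\Lambda(E)\le\frac12$ for
small $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
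By Lemma~\ref{lem:mix}, \eqref{eq:mix} holds with $R=12/(\gamma d)$. Then
\eqref{eq:A} holds with $t=(\alpha^3/R)^{1/2}$ and
$\ell=\lceil8\gamma^{-1}\log p\rceil$. Apply Proposition~\ref{prop:outer}
to $\pm H$.
\end{proof}

In the inner regime, we can come close enough to the spectrum to isolate
the top eigenvector.

\begin{prop}[Inner regime]\label{prop:inner}
Assume \eqref{eq:A} and \eqref{eq:B}. Then w.o.p.\
$\lambda:=\lmax(H)=2+o(1)$, and every unit vector $u$ with $Hu=\lambda u$
satisfies
$$
	\|NSu^2-1\|_\infty=o(1),\qquad\|u\|_\infty^2\lesssim p/N.
$$
\end{prop}

\begin{proof}
Let $\eta:=pt/N$, and note that $\eta\ll t^{-2}$. Summing the squares of
the third term in $\Lambda(E_0)$ over $a,b$ gives
$\|G'\|_\HS\le N\varrho\ll1/\eta$, so that $E_0-\lambda\ge3\eta$. Moreover,
$\Lambda(E_0)\le\frac12$ remains true with the parameters of the inner
regime, as $\|Sg-1\|_\infty\le2/t$ at $E_0$.

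\smallskip
\emph{Step 1: an operator bound.}
Suppose that $\Lambda(E)\le1$ at an inner grid point, and take $w=\xi$
standard Gaussian. By Lemma~\ref{lem:gauss}a and \eqref{eq:theta}, we have
$W\lesssim\tau$ and $\|\psi\|_2\lesssim\|G\|_\sharp$ w.o.p. As
$T_a-\|\psi\|_2^2/N=\langle\xi,G(s_a^2-\frac1N)G\xi\rangle$, it follows
from \eqref{eq:inner} and Lemma~\ref{lem:gauss}b that
\begin{equation}\label{eq:op}
	\bigg\|G\bigg(s_a^2-\frac1N\bigg)G\bigg\|\le
	\frac{o(1)}N\bigg(\frac{\Tr G^2}p+\|G\|^2\bigg)+\frac{C\tau}p.
\end{equation}

\emph{Step 2: the induction.}
Let $E\ge\lambda+\eta$ be an inner grid point, and suppose that
$\Lambda\le1$ at all grid points of $[E,E_0]$. We claim that
$\Lambda(E)\le\frac23$. The first term in $\Lambda$ is at most $\frac12$ by
\eqref{eq:inner}, and the third does not depend on $E$. For the fourth
term, note that
$$
	\Delta=\int_E^{E_0}G(E')^2dE',\qquad
	\int_E^{E_0}\|G(E')\|^2dE'\le\frac1\eta,
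$$
and that $\Tr(s_a\Delta s_a)=v_a(E)-v_a(E_0)\le8/t$ for all $a$. In
particular $\Tr\Delta\le8N/t$. We now integrate \eqref{eq:op}, using
$\|s_aG^2s_a\|=\|Gs_a^2G\|$; the error between grid points is negligible.
This gives
$$
	\|s_a\Delta s_a\|\le\frac{1+o(1)}{N\eta}+\frac{o(1)}{pt}
	+\frac{C\tau}{pt^2}\le\frac2{pt}=\frac\omega2.
$$
By \eqref{eq:mono}, the fourth term is at most $\frac12$. Finally,
$\|s_a\Delta s_a\|_\sharp^2\le8\omega/t+p\omega^2\ll\Psi^2$, so
\eqref{eq:mono} and $\Lambda(E_0)\le\frac12$ show that the second term is
at most $\frac12+o(1)$. This proves the claim.

Proposition~\ref{prop:self} also gives $E\ge2-\frac12t^{-2}$, so the next
grid point is again in the inner regime. The induction therefore continues
until it reaches a grid point $E$ with
$$
	\eta\le E-\lambda\le2\eta,\qquad\Lambda(E)\le1.
$$
In particular, $\lambda=2+o(1)$. We fix this $E$ from now on.

\smallskip
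\emph{Step 3: the eigenvector.}
As $E_0-E\ge\eta$ and $E-\lambda\ge\eta$, functional calculus gives
$G^2\le2\Delta/\eta$. Thus $\Tr G^2\le16N/(t\eta)=16p/\eta^2$ and
$\|G\|_\sharp^2\lesssim p/\eta^2$. We also have $\tau\ll p/(N\eta^2)$ by
\eqref{eq:A}. Testing \eqref{eq:op} against $u$ now yields
$$
	\frac{|(Su^2)_a-1/N|}{4\eta^2}\le\frac{o(1)}{N\eta^2},
$$
which is the first bound. For the second, note that $\psi=G\xi$ satisfies
$\|\psi\|_*^2\lesssim p/(N\eta^2)$ by \eqref{eq:inner}. Hence
$\langle Ge_x,\xi\rangle^2=\psi_x^2\lesssim p^2/(N\eta^2)$ by
Lemma~\ref{lem:point}, and $\|Ge_x\|_2^2\lesssim p/(N\eta^2)$ by
Lemma~\ref{lem:gauss}b. It remains to note that
$|u_x|\le2\eta\|Ge_x\|_2$.
\end{proof}

\section{Comparison with a uniform random vector}\label{sec:sphere}

We now show that any approximate top eigenvector whose mass is evenly
spread over neighborhoods is close to a uniform random vector. The idea is
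that on such vectors, the quadratic form of $H$ can be compared with a
linear Gaussian process, just as for the GOE. A related phenomenon for the
almost eigenvectors of random regular graphs was found by Backhausz and
Szegedy \cite{BS} using entropy methods.

\begin{prop}[Flat vectors are uniform]\label{prop:sphere}
Suppose that $\max_{x,y}S_{xy}\ll1/p$. Let $0<\varepsilon\ll1$ and
$$
	\mathcal F:=\{y\in\Sb^{N-1}:\|NSy^2-1\|_\infty\le\varepsilon\}.
$$
If $u\in\mathcal F$ and $|\langle u,Hu\rangle|\ge2-\varepsilon$ with
probability $1-o(1)$, then $u$ satisfies Definition~\ref{def:deloc}c.
\end{prop}

\begin{proof}
For $y,z\in\mathcal F$, we can estimate
\begin{align*}
	\EE(\langle y,Hy\rangle-\langle z,Hz\rangle)^2
	&\le2\sum_{i,j}S_{ij}(y_iy_j-z_iz_j)^2\\
	&=\langle(y-z)^2,S(y+z)^2\rangle+\langle y^2-z^2,S(y^2-z^2)\rangle\\
	&\le\tfrac4N\big((1+\varepsilon)\|y-z\|_2^2+\varepsilon\big).
\end{align*}
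Fix $\kappa>0$, and let $K\subseteq\Sb^{N-1}$ be a closed set that meets
$\mathcal F$ and satisfies $\PP[\dist(U_N,K)>\kappa]\ge\kappa$. Let
$\mathcal N$ be a maximal $\varepsilon^{1/4}$-separated subset of
$K\cap\mathcal F$. For $y,z\in\mathcal N$, the above variance is at most
$\frac{4+o(1)}N\|y-z\|_2^2$. The Sudakov--Fernique inequality therefore
gives, for a standard Gaussian vector $\xi$,
\begin{align*}
	\EE\max_{y\in\mathcal N}\langle y,Hy\rangle
	&\le\frac{2+o(1)}{\sqrt N}\,\EE\max_{y\in K}\langle\xi,y\rangle\\
	&\le(2+o(1))\big(1-\tfrac12\EE\dist(U_N,K)^2\big)
	\le2-\kappa^3+o(1).
\end{align*}
The variance of this maximum is at most $4/N$ by the Gaussian Poincar\'e
inequality. The same bounds hold for $-H$. Using \eqref{eq:bvh} to pass
from $\mathcal N$ to $K\cap\mathcal F$, we conclude that
$\PP[u\in K]=o(1)$ uniformly over all such $K$.

It follows that for large $N$, \emph{every} closed set $K$ satisfies
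$$
	\PP[u\in K]\le\PP[\dist(U_N,K)\le\kappa]+\kappa.
$$
By Strassen's theorem \cite[Theorem 11.6.2]{Dud}, there is a coupling with
$\PP[\|u-U_N\|_2>2\kappa]\le2\kappa$. As $\kappa$ is arbitrary, the proof
is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We have already checked \eqref{eq:A} and \eqref{eq:B}. Applying
Proposition~\ref{prop:inner} to $H$ and $-H$ gives properties a.\ and b.,
and shows that $\|H\|=2+o(1)$. Property c.\ then follows from
Proposition~\ref{prop:sphere}.
\end{proof}

\section{Proof of localization for
\texorpdfstring{$\gamma^3d\ll\log^2N$}{small degree}}\label{sec:loc}

To prove Theorem~\ref{thm:main}(ii), we start from a good expander and slow
down the random walk in a region of size $dN^{o(1)}$. This increases the
shift $\pi_x$ in that region, which pushes an eigenvalue beyond the
spectrum of the rest of the graph.

\subsection{The construction}

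Let $1\le k\le k':=\lfloor d/12\rfloor$ be an integer, and let
$\beta:=k/d$ and $q:=d-3k$. Take a simple $3$-regular graph $\mathcal B$ on
$2\lfloor N/2q\rfloor$ vertices whose spectral gap is bounded below by a
universal constant \cite{HLW}. Assign a weight $k_e\in\{k,k'\}$ to each of
its edges. Replace each vertex $i$ by a \emph{block} $\{i\}\times\Z/q\Z$,
and join $(i,x)$ to $(j,y)$ whenever, modulo $q$,
$$
	x+y\in\begin{cases}
	\{1,\ldots,k_e\}&\text{if }e=\{i,j\}\text{ is an edge of }\mathcal B,\\
	\{1,\ldots,d-\sum_{e\ni i}k_e\}&\text{if }i=j.
	\end{cases}
$$
This defines a $d$-regular graph with $N-O(d)$ vertices.

Its spectral gap is at least $c_1\min_ek_e/d$ for a universal
$c_1\in(0,1]$. To see this, let $f$ be a function with mean $f_i$ on block
$i$. The complement of the graph inside a block has degree at most $q/4$.
The edges inside block $i$ therefore contribute at least
$\frac q2\sum_x(f(i,x)-f_i)^2$ to the sum of squared differences of $f$
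over all edges. By Jensen's inequality, the edges above $e=\{i,j\}$
contribute at least $k_eq(f_i-f_j)^2$. The claim follows from the
Poincar\'e inequality on $\mathcal B$.

We choose $k=\lceil\gamma d/c_1\rceil$. Then $\beta\asymp\gamma$, and
$\beta$ is smaller than any given universal constant if $\gamma_0$ is
small. By assumption, there is an integer $L$ with
\begin{equation}\label{eq:L}
	\sqrt{\beta^3d}\ll L\ll\log N.
\end{equation}
Fix a root of $\mathcal B$, and call the distance of a block to the root
its \emph{level}. Let $\Gamma$ be the graph in which the edges of
$\mathcal B$ that touch a block of level at most $L$ have weight $k$, and
all others have weight $k'$. Then $\Gamma$ has spectral gap at least
$c_1\beta\ge\gamma$. Each block of level at most $L$ is a complete graph
with loops, which the random walk leaves with probability $3\beta$ per
step.

From now on, $H$ is the normalized matrix of $\Gamma$. Set
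$$
	R:=\frac{12}{c_1\beta d},\qquad t:=(\alpha^3/R)^{1/2},\qquad
	\kappa:=\frac1{20\beta d}.
$$
As in the proof of Theorem~\ref{thm:norm}, assumption \eqref{eq:A} holds.
Note that $t\gg1/\beta$ and $\kappa\le t^{-2}$. We write $1_B$ for the
coordinate projection onto a block $B$.

\subsection{An eigenvalue beyond the edge}

We first show that the resolvent is large inside the complete blocks.

\begin{lem}\label{lem:tadpole}
W.o.p., $\|1_BG(E_0)1_B\|_\HS^2\ge q/(8\beta)$ for every block $B$ of level
at most $L$.
\end{lem}

\begin{proof}
We work in the outer regime at $E=E_0$, where $1-m^2\le2/t\ll\beta$. For
$a,x\in B$, counting only paths that stay in $B$ gives
$$
	\theta^a_x=\sum_{j\ge0}m^{2j}(S^{j+1})_{ax}\ge
	\frac1d\sum_{j\ge0}m^{2j}(1-3\beta)^j\ge\frac1{4\beta d}.
$$
Let $w$ have independent symmetric entries $\pm q^{-1/2}$ on $B$ and vanish
elsewhere. Then $W\lesssim R$ by \eqref{eq:theta}. By \eqref{eq:outer} and
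Proposition~\ref{prop:outer},
$$
	T_a\ge\frac{m^2}{4\beta d}-C\alpha R\ge\frac1{5\beta d}
$$
for $a\in B$, provided that the universal constant $\alpha$ was chosen
small enough. Averaging over $w$ yields
$\|s_aG1_B\|_\HS^2\ge q/(6\beta d)$.

The average of $s_a^2$ over $a\in B$ is
$\frac1d1_B+\frac\beta q\sum_{B'}1_{B'}$, where $B'$ ranges over the three
adjacent blocks. For any block $B'$, the average of $s_a^2$ over $a\in B'$
is at least $\frac3{4q}1_{B'}$, so $\Lambda(E_0)\le1$ implies
$\|1_{B'}G1_B\|_\HS^2\le2q^2\Psi^2$. Consequently,
$$
	\frac1{qd}\|1_BG1_B\|_\HS^2\ge\frac1{6\beta d}-6\beta\Psi^2
	\ge\frac1{8\beta d},
$$
where we used that $\Psi^2=R/\alpha$ and that $\beta$ is small.
\end{proof}

From this point on $\alpha$ is fixed, and constants may depend on it.

\begin{prop}\label{prop:outlier}
We have $\lmax(H)>2+\kappa/2$ with probability $1-o(1)$.
\end{prop}

\begin{proof}
Let $E=2+\kappa$ and $E_1=2+2t^{-2}$. Denote by $\Omega_0$ the event that
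$\lmax(H)\le2+\kappa/2$ and that the conclusion of
Proposition~\ref{prop:outer} holds. We must show that
$\PP[\Omega_0]=o(1)$. On $\Omega_0$, every eigenvalue $\lambda$ satisfies
$E_1-\lambda\le C(E-\lambda)$. Therefore
$$
	G(E)\le CG(E_0),\qquad0\le G(E)-G(E_0)\le C(G(E_0)-G(E_1)).
$$
As $\|Sg-1\|_\infty\lesssim1/t$ at $E_0$ and at $E_1$, it follows using
\eqref{eq:mono} that at energy $E$
$$
	\Lambda':=\frac1{\Psi'}\max\Big\{\|Sg-1\|_\infty,\,
	\max_{a,b}\|s_aGs_b\|_\sharp\Big\}\le1\quad\text{on }\Omega_0,
$$
where $\Psi':=C'/t$ for a large constant $C'$. Set $\Lambda'=\infty$ if
$E\le\lmax(H)$, and let $\chi=\min\{1,(2-\Lambda')_+\}$. The results of
section~\ref{sec:res} apply on the support of $\chi$, with $m=1$ and with
$\Psi'$ in place of both $\Psi$ and $h$. Note that
$\Psi'\asymp\sqrt\kappa$.

Start the random walk on $\Gamma$ uniformly in the root block, and stop it
when it first reaches level $L$. Let $\mu$ be its expected occupation
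measure before this time, normalized to be a probability vector. The
expected stopping time is at least $L/(3\beta)$, so telescoping gives
$\|\mu-S\mu\|_1\le6\beta/L$. The probability vector $\theta:=S\mu$ is
constant on blocks and is supported on levels at most $L$.

Define $D$ and $V$ using these weights and $M=M^g$. Since
$\zeta_x^{-1}\ge2-\zeta_x=1+v_x-\kappa$, equation \eqref{eq:geq} gives
$$
	D\le\langle\mu-S\mu,v\rangle+\kappa-(1-o(1))\langle\theta,\pi\rangle
	+o(\kappa)
$$
w.o.p.\ on $\{\chi>0\}$. The first term is at most $12\beta\Psi'/L$, which
is $o(\kappa)$ by \eqref{eq:L}. On the other hand, $G(E)\ge G(E_0)$ and
$g_x\le2$. By Lemma~\ref{lem:tadpole}, the average of $\pi_x$ over any
block of level at most $L$ is therefore at least
$$
	\frac1{8\beta d}-\frac4d\ge\frac94\kappa.
$$
Thus $D\le-\kappa$ w.o.p.\ on $\{\chi>0\}$.

Finally, $\|n\|_\infty\lesssim\Psi'$ and
$\|s_aGs_b\|\le2\Psi'/\sqrt p$. Lemma~\ref{lem:der} then gives, as in the
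proof of Lemma~\ref{lem:cut},
$|\partial_V\chi|\lesssim\delta(G)\lesssim\kappa/\sqrt p$ w.o.p. The
identity $\EE[\chi D]=\EE[\partial_V\chi]$ now forces $\EE\chi=o(1)$. As
$\chi=1$ on $\Omega_0$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $H_{\rm out}$ be the submatrix of $H$ on levels at least $L+2$. It has
the same law as a submatrix of the model in which all weights equal $k'$.
That model has a universal spectral gap, so Theorem~\ref{thm:norm} gives
$\|H_{\rm out}\|\le2+C/d\le2+\kappa/4$ for small $\beta$, with probability
$1-o(1)$. We work on this event, and we may also assume that
$2+\kappa/2<\lambda:=\|H\|\le3$ by Proposition~\ref{prop:outlier} and
\eqref{eq:bvh}. Replacing $H$ by $-H$ if necessary, we have $Hu=\lambda u$.

Write $u=u_{\rm in}+u_{\rm out}$, where $u_{\rm out}$ is the restriction of
$u$ to levels at least $L+2$. The eigenvalue equation gives
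$$
	\tfrac\kappa4\|u_{\rm out}\|_2\le
	\|(\lambda-H_{\rm out})u_{\rm out}\|_2\le3\|u_{\rm in}\|_2,
$$
so $\|u_{\rm in}\|_2\gtrsim\kappa\gtrsim1/d$. As $u_{\rm in}$ is supported
on at most $2^{L+3}d=dN^{o(1)}$ coordinates, we obtain
$\|u\|_\infty\ge d^{-3/2}N^{-o(1)}$.

Now suppose that $\gamma$ is bounded away from zero. Let $u^j$ be the
restriction of $u$ to level $j$, let $\varphi_j=\min\{1,(j-L-1)_+/L\}$, and
let $y=\sum_j\varphi_ju^j$. Then $y$ is supported on levels at least $L+2$.
As $Hu=\lambda u$ and $H$ only couples equal or adjacent levels, the usual
IMS localization identity gives
$$
	\tfrac\kappa4\|y\|_2^2\le\langle y,(\lambda-H)y\rangle
	=\sum_j(\varphi_{j+1}-\varphi_j)^2\langle u^j,Hu^{j+1}\rangle
	\le\frac3{L^2}.
$$
By \eqref{eq:L}, $\kappa L^2\to\infty$ and hence $\|y\|_2=o(1)$. Thus all
but $o(1)$ of the mass of $u$ lies on levels at most $2L$. As
$d\ll\log^2N$ and $L\ll\log N$, these levels contain $N^{o(1)}$ vertices.
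\end{proof}

\appendix

\section{Mixing estimates}\label{sec:mix}

It remains to verify \eqref{eq:mix} in the two cases used in the
introduction.

\begin{lem}\label{lem:mix}
A $d$-regular graph with spectral gap at least $\gamma\le\frac12$ satisfies
\eqref{eq:mix} with $R=12/(\gamma d)$. The periodic band pattern of odd
width $d\ge3$ satisfies \eqref{eq:mix} with $R=CN/d^2$ and
$\gamma=cd^2/N^2$.
\end{lem}

\begin{proof}
Let $a_i:=\max_{x,y}|(SP^iS)_{xy}-\frac1N|$. Iterating
$P^j=\frac12P^{j-1}+\frac12P^{j-1}S$ gives
$SP^j=2^{-j}S+\sum_{i<j}2^{i-j}SP^iS$, so that
\begin{equation}\label{eq:conv}
	r_j\le\frac{2^{-j}}d+\sum_{i<j}2^{i-j}a_i.
\end{equation}
As $P\ge0$ and $\|Se_x\|_2^2=1/d$, the spectral gap gives
$a_i\le(1-\gamma/2)^i/d$. Since $1-\gamma/2\ge\frac34$, we obtain
$r_j\le3e^{-\gamma j/2}/d$, and the first claim follows by summation.

For the band pattern, $S$ is circulant with eigenvalues
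$\sigma_l=\frac{\sin(\pi ld/N)}{d\sin(\pi l/N)}$, $-N/2<l\le N/2$. These
satisfy $1-\sigma_l\gtrsim\min\{1,(ld/N)^2\}$ and
$\frac1N\sum_l\sigma_l^2=\frac1d$. Therefore
$$
	a_i\le\frac1N\sum_{l\ne0}\sigma_l^2\bigg(\frac{1+\sigma_l}2\bigg)^i
	\le\frac2N\sum_{1\le l\le N/d}e^{-cil^2d^2/N^2}+\frac{e^{-ci}}d
$$
for a universal $0<c\le\frac12$. Hence
$\sum_{i\ge k}a_i\lesssim(N/d^2)e^{-ckd^2/N^2}$, and the second claim
follows from \eqref{eq:conv}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADK} J.~Alt, R.~Ducatez, and A.~Knowles.
Delocalization transition for critical Erd\H{o}s--R\'enyi graphs.
\emph{Comm. Math. Phys.} 388 (2021).

\bibitem{BS} \'A.~Backhausz and B.~Szegedy.
On the almost eigenvectors of random regular graphs.
\emph{Ann. Probab.} 47 (2019).

\bibitem{BvH} A.~S. Bandeira and R.~van Handel.
Sharp nonasymptotic bounds on the norm of random matrices with independent
entries. \emph{Ann. Probab.} 44 (2016).

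\bibitem{BP} F.~Benaych-Georges and S.~P\'ech\'e.
Largest eigenvalues and eigenvectors of band or sparse random matrices.
\emph{Electron. Commun. Probab.} 19 (2014).

\bibitem{BrvH} T.~Brailovskaya and R.~van Handel.
Extremal random matrices with independent entries and matrix
superconcentration inequalities. arXiv:2401.06284.

\bibitem{Cha} S.~Chatterjee.
Stein's method for concentration inequalities.
\emph{Probab. Theory Related Fields} 138 (2007).

\bibitem{Dro} R.~Drogin.
Localization of one-dimensional random band matrices. arXiv:2508.05802.

\bibitem{DYYY} S.~Dubova, F.~Yang, H.-T. Yau, and J.~Yin.
Delocalization of non-mean-field random matrices in dimensions $d\ge3$.
arXiv:2507.20274.

\bibitem{Dud} R.~M. Dudley.
\emph{Real Analysis and Probability}. Cambridge University Press, 2002.

\bibitem{EKYY} L.~Erd\H{o}s, A.~Knowles, H.-T. Yau, and J.~Yin.
Delocalization and diffusion profile for random band matrices.
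\emph{Comm. Math. Phys.} 323 (2013).

\bibitem{ER} L.~Erd\H{o}s and V.~Riabov.
The zigzag strategy for random band matrices. Preprint, 2025.

\bibitem{HHY} Y.~He, J.~Huang, and H.-T. Yau.
Gaussian waves and edge eigenvectors of random regular graphs.
arXiv:2502.08897.

\bibitem{HKM} Y.~He, A.~Knowles, and M.~Marcozzi.
Local law and complete eigenvector delocalization for supercritical
Erd\H{o}s--R\'enyi graphs. \emph{Ann. Probab.} 47 (2019).

\bibitem{HKR} Y.~He, A.~Knowles, and R.~Rosenthal.
Isotropic self-consistent equations for mean-field random matrices.
\emph{Probab. Theory Related Fields} 171 (2018).

\bibitem{HLW} S.~Hoory, N.~Linial, and A.~Wigderson.
Expander graphs and their applications.
\emph{Bull. Amer. Math. Soc.} 43 (2006).

\bibitem{LS} J.~O. Lee and K.~Schnelli.
Local law and Tracy--Widom limit for sparse random matrices.
\emph{Probab. Theory Related Fields} 171 (2018).

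\bibitem{LZ1} D.-Z. Liu and G.~Zou.
Edge statistics for random band matrices. Preprint, 2023.

\bibitem{LZ2} D.-Z. Liu and G.~Zou.
Edge universality for inhomogeneous random matrices. arXiv:2508.17838.

\bibitem{SvH} L.~Shou and R.~van Handel.
A localization-delocalization transition for nonhomogeneous random
matrices. arXiv:2307.16011.

\bibitem{Sod} S.~Sodin.
The spectral edge of some random band matrices.
\emph{Ann. of Math.} 172 (2010).

\bibitem{YangYin} F.~Yang and J.~Yin.
Delocalization of random band matrices at the edge. arXiv:2505.11993.

\bibitem{YauYin} H.-T. Yau and J.~Yin.
Delocalization of one-dimensional random band matrices. arXiv:2501.01718.

\end{thebibliography}

\end{document}
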